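\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Example}[subsection]{\bf Example}
\newtheorem{Remark}[subsection]{\bf Remark}
\numberwithin{equation}{subsection}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\KM}{{\mathrm K}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\Or}{{\mathrm O}}
\newcommand{\Witt}{{\mathrm W}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}

\begin{document}

\title[Generators of Large Index]
{The $n$-Torsion of the Brauer Group\\ Needs Generators of Large Index}
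\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be a power of a prime $p$. The $n$-torsion of the Brauer group of a field is generated by algebras of degree $n$ when $n=p$, or when the field contains the $n$-th roots of unity. We prove that this fails in general. If $p$ is odd and $n\geq p^4$, there is a rational function field over $\Q$ for which every generating set contains a class of index at least $n^{n/p^3}$. For $p=2$ and $n\geq 32$ the bound is $n^{n/16}$. For odd $p$, Merkurjev's upper bound is $n^{n/p}$.
\end{abstract}
\maketitle

\section{Introduction}

When a field $F$ contains the $n$-th roots of unity, the Merkurjev--Suslin theorem \cite{MS} shows that the group ${}_n\Br(F)$ of Brauer classes killed by $n$ is generated by symbol algebras of degree $n$. Many computations in the Brauer group start from this fact, and one would like to know how much of it holds over an arbitrary field. A weak form is posed as Problem 3.4 in the survey of Auel, Brussel, Garibaldi, and Vishne \cite{ABGV}: is ${}_n\Br(F)$ always generated by central simple algebras of degree $n$, with no condition on their structure? We prove that it is not, and that generators of very large index can be unavoidable.

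Say that ${}_n\Br(F)$ is \emph{generated in index at most $N$} if every element is a sum of elements of ${}_n\Br(F)$ of index at most $N$. By primary decomposition the problem reduces to the case where $n$ is a power of a prime $p$, and it then asks whether ${}_n\Br(F)$ is generated in index at most $n$. This is trivially so over a field of Brauer dimension one, where period equals index. The problem is weaker than Albert's question about generation by \emph{cyclic} algebras of degree $n$ \cite[Problem 3.1]{ABGV}, and correspondingly harder to refute, since algebras of period and degree $n$ need not be cyclic, or even crossed products.

The earlier results on the problem are positive. The answer is yes in characteristic $p$ by Albert \cite{Alb}, and for $n=p$ by Merkurjev \cite{M83}. For $n=5$ the generators can be taken cyclic \cite{Mat}, and in fact all division algebras of degree five are now known to be cyclic \cite{BV}. Cyclic generators also exist over the function field of an $l$-adic curve when $l\neq p$ \cite{BMT}. See \cite{MW} and \cite{Vi} for more on fields without roots of unity. For general prime powers the closest result is Merkurjev's theorem \cite{M85}, which we quote from \cite[\S 3]{ABGV}: if the characteristic is not $p$, and either $p$ is odd or $\sqrt{-1}\in F$, then ${}_n\Br(F)$ is generated in index at most $n^{n/p}$. We know of no earlier lower bound other than the trivial one, $n$.

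In this paper we show that Merkurjev's exponent $n/p$ has the right order of growth for each fixed $p$. Put $g=n/p^3$ if $p$ is odd and $g=n/16$ if $p=2$, and suppose $g>1$. We construct a class of period $n$ over a rational function field $\Q(T_1,\dots,T_d)$ that is not a sum of $n$-torsion classes of index less than $n^g$ (Theorem~\ref{overk}). Hence Problem 3.4 has a negative answer for every integer divisible by $32$ or by the fourth power of an odd prime. Our argument does not decide the smaller prime powers $p^2$, $p^3$, and $16$.

The method comes from Brussel's noncyclic division algebras over $\Q_2((t))$ \cite{Br}. There, Albert's norm criterion (see \cite{AFSS}) limits which characters extend to characters of larger order, and the resulting obstruction is computed by corestriction, over a field with two successive valuations whose last residue characteristic divides the degree. We apply this idea one cohomological degree higher. A Brauer class of order $p$ extends to one of order $n$ only if a differential form attached to it is a trace from the cyclotomic extension (Proposition~\ref{norm}). We choose two successive valuations so that this extension is unramified for the first and has purely inseparable residue extension for the second. The leading term of a trace is then either zero or a form of rank $2g$ (Proposition~\ref{charp}), and the second case forces the index to be at least $n^g$ (Proposition~\ref{index}). The passage from symbols to logarithmic forms on the residue field is that of Bloch and Kato \cite{BK}. Parimala and Suresh \cite{PS} used it to bound the index of classes of period $p$ from below, and our proof of the index bound borrows the use of divided powers from Kahn \cite{Ka}.

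\section{Notation and Background}

\subsection{For Fields Containing Roots of Unity}\label{symbols}
Write $\per(\beta)$ and $\ind(\beta)$ for the period and index of a Brauer class, and $\beta_E$ for its restriction to a field $E$. If $E/F$ is Galois with group $\Gamma$ and $\beta\in\Br(E)$, then $(\cor_{E/F}\beta)_E=\sum_{\gamma\in\Gamma}\gamma\beta$.

Let $\KM_*(E)$ be the Milnor ring of a field $E$. It is graded-commutative and $\{a,a\}=\{a,-1\}$, so the elements of $\KM_2(E)$ commute and the square of a symbol $\{a,b\}$ is killed by $2$. For a finite extension $E'/E$ there is a norm homomorphism $\Nm:\KM_*(E')\to\KM_*(E)$ of degree zero, with $\Nm(x_{E'})=[E':E]\,x$ \cite[Ch.~7]{GS}.

Suppose $E$ has characteristic zero and contains a primitive $n$-th root of unity $\zeta$. The Galois symbol takes values in ${}_n\Br(E)\otimes\mu_n$; write it as $x\mapsto h(x)\otimes\zeta$. The Merkurjev--Suslin theorem \cite{MS} states that
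\[h:\KM_2(E)\longrightarrow{}_n\Br(E)\]
is surjective with kernel $n\KM_2(E)$. The Galois symbol is functorial in $E$. In particular, if $\sigma$ is an automorphism of $E$ with $\sigma\zeta=\zeta^u$, then
\begin{equation}\label{twist}
h(\sigma x)=u\cdot\sigma h(x).
\end{equation}

\subsection{For Rational Function Fields}\label{rational}
Let $E=E_0(X_1,\dots,X_{2g})$, in any characteristic. For $a\in E^\times$ put
\[\lambda(a)=\Big(\frac1a\frac{\partial a}{\partial X_i}\Big)_{1\leq i\leq 2g}\in E^{2g}.\]
The map $\lambda$ is a homomorphism, and $\lambda(1-a)$ is proportional to $\lambda(a)$. Hence there is a ring homomorphism
\[\Omega:\KM_*(E)\longrightarrow\textstyle\bigwedge E^{2g},\qquad
\Omega\{a_1,\dots,a_r\}=\lambda(a_1)\wedge\dots\wedge\lambda(a_r).\]
We identify $\bigwedge^2E^{2g}$ with the alternating $2g\times 2g$ matrices, and $\bigwedge^{2g}E^{2g}$ with $E$. Then $\omega^g=g!\Pf(\omega)$ for $\omega\in\bigwedge^2E^{2g}$, and the Pfaffian satisfies $\Pf(\omega)^2=\det(\omega)$.

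Let $B$ be a discretely valued field with uniformizer $\pi$ and residue field $\bar B$. The \emph{Gauss valuation} on $B(T_1,\dots,T_r)$ assigns to a polynomial the least value of its coefficients. It has uniformizer $\pi$ and residue field $\bar B(T_1,\dots,T_r)$, and it is the only extension for which the $T_i$ are units whose residues are algebraically independent over $\bar B$. Each $\partial=\partial/\partial T_i$ preserves the valuation ring and commutes with reduction. So if $a=\pi^ja_1$ with $a_1$ a unit, then
\begin{equation}\label{gauss}
\partial a/a\text{ is integral, with residue }\partial\bar a_1/\bar a_1.
\end{equation}

We will use \emph{Speiser's lemma} \cite[\S2.3]{GS} in the following form. Suppose a finite group $\Gamma$ acts on $B(T_1,\dots,T_r)$, preserving the field $B$ and the $B$-span of the $T_i$, and acting faithfully on $B$. Then the span has a basis $T'_1,\dots,T'_r$ fixed by $\Gamma$, and the fixed field is $B^\Gamma(T'_1,\dots,T'_r)$.

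\subsection{For Fields of Characteristic $p$}\label{witt}
Let $\Witt_m$ denote the Witt vectors of length $m$, with components numbered $1,\dots,m$. The $i$-th component of $x\pm y$ is $x_i\pm y_i$ plus a polynomial over $\F_p$ in the earlier components. The element $1\in\Witt_m(\F_p)$ has additive order $p^m$. If $\ell/K$ is cyclic of degree $p^m$ in characteristic $p$, with group $\Gamma=\langle\sigma\rangle$, then $\mathrm H^1(\Gamma,\Witt_m(\ell))=0$, so there is a vector $\xi\in\Witt_m(\ell)$ with $\sigma\xi=\xi+1$. See \cite[II.6, X.3]{Se}.

Conversely, let $z_1,\dots,z_m$ be variables over a field $B$ of characteristic $p$, and let $\sigma$ act on $B(z)$ by the Witt vector translation $z\mapsto z+1$. This action has order $p^m$. The components $a_i$ of the Witt vector difference $(z_1^p,\dots,z_m^p)-z$ are invariant, and
\begin{equation}\label{asw}
a_i=z_i^p-z_i+b_i(z_1,\dots,z_{i-1})
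\end{equation}
for polynomials $b_i$ over $\F_p$. These equations show $[B(z):B(a)]\leq p^m$, so $B(a)$ is the fixed field.

\section{Results}

Fix a prime $p$ and an integer $s\geq1$. Let $q=p$ if $p$ is odd and $q=4$ if $p=2$, and put
\[g=p^s,\qquad m=s+2,\qquad n=qp^m,\qquad u=1+q.\]
Then $g=n/(qp^2)$, as in the introduction. The integer $u$ has order $p^m$ modulo $n$, and
\[u^{p^m}-1=ne\quad\text{with $e$ prime to $p$.}\]

The first two propositions share the following setting. Let $E_0$ be a field of characteristic zero containing a primitive $n$-th root of unity $\zeta$, with a discrete valuation whose residue field $\ell_0$ has characteristic $p$. Give $E=E_0(X_1,\dots,X_{2g})$ the Gauss valuation, with valuation ring $\Or_E$ and residue field $\ell=\ell_0(X_1,\dots,X_{2g})$. By \eqref{gauss}, $\Omega$ takes integral values on $\KM_*(E)$. Write $\bar\Omega(x)$ for the residue of $\Omega(x)$. Again by \eqref{gauss},
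\[\bar\Omega(\KM_2(E))=\Omega(\KM_2(\ell)).\]
Since $n=0$ in $\ell$, the map $\bar\Omega$ kills the kernel of $h$. We obtain a homomorphism
\[\rho:{}_n\Br(E)\longrightarrow\textstyle\bigwedge^2\ell^{2g},\qquad \rho(h(x))=\bar\Omega(x).\]

\begin{Proposition}\label{index}
Let $\beta\in{}_n\Br(E)$, and suppose the matrix $\rho(\beta)$ is nonsingular. Then $\per(\beta)=n$, and $n^g$ divides $\ind(\beta)$.
\end{Proposition}

\begin{proof}
Write $\beta=h(x)$. By hypothesis $\Pf(\Omega(x))$ is a unit of $\Or_E$. If $(n/p)\beta=0$, then $(n/p)x=nx'$ for some $x'\in\KM_2(E)$. Since $E$ has characteristic zero, this gives $\Omega(x)=p\,\Omega(x')$, and so $\rho(\beta)=0$. Therefore $\per(\beta)=n$.

Let $E'/E$ be a splitting field of degree $\nu=\ind(\beta)$. By the Merkurjev--Suslin theorem over $E'$, we have $x_{E'}=ny$ for some $y\in\KM_2(E')$. Write $y$ as a sum of symbols $y_i$, and let
\[y^{[g]}=\sum_{i_1<\dots<i_g}y_{i_1}\cdots y_{i_g}\in\KM_{2g}(E').\]
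The $y_i$ commute and $2y_i^2=0$, so $2y^g=2\,g!\,y^{[g]}$. Hence $2x_{E'}^g=2\,g!\,n^gy^{[g]}$, and taking norms,
\[2\nu\,x^g=2\,g!\,n^g\,\Nm(y^{[g]})\quad\text{in }\KM_{2g}(E).\]
Apply $\Omega$, and cancel $2\,g!$ in the field $E$. The result is
\[\nu\,\Pf(\Omega(x))=n^g\,\Omega(\Nm(y^{[g]}))\in n^g\Or_E.\]
Thus the valuation of $\nu$ is at least that of $n^g$. The valuation restricts to the $p$-adic one on $\Q$, and $n$ is a power of $p$, so $n^g$ divides $\nu$.
\end{proof}

The next proposition takes the place of Albert's norm criterion.

\begin{Proposition}\label{norm}
Let $\Gamma=\langle\sigma\rangle$ be a group of order $p^m$ acting on $E$. Suppose that $\Gamma$ preserves $E_0$ and its valuation, fixes each $X_i$, and acts faithfully on $\ell$, and that $\sigma\zeta=\zeta^u$. Put $F=E^\Gamma$ and $K=\ell^\Gamma$, and apply $\Tr=\Tr_{\ell/K}$ to matrices entry by entry.
\begin{enumerate}[\rm(i)]
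\item If $\beta\in{}_n\Br(F)$, then $\rho(\beta_E)\in\Tr\Omega(\KM_2(\ell))$.
\item If $\beta\in{}_n\Br(E)$, then $\rho(\sum_{\gamma\in\Gamma}\gamma\beta)=\Tr\rho(\beta)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The automorphism $\sigma$ commutes with each $\partial/\partial X_i$, so it commutes with $\Omega$ and $\bar\Omega$. Since $u\equiv1\pmod p$, it also commutes with $\rho$, by \eqref{twist}. This proves (ii).

For (i), write $\beta_E=h(x)$. The class $\beta_E$ is fixed by $\sigma$, so $h(\sigma x)=u\,h(x)$ by \eqref{twist}. Therefore
\[(\sigma-u)x=ny\]
for some $y\in\KM_2(E)$. The element $P=\sum_{i=0}^{p^m-1}u^{p^m-1-i}\sigma^i$ of $\Z[\Gamma]$ satisfies $P(\sigma-u)=1-u^{p^m}=-ne$, so $-ne\,x=nPy$. Apply $\Omega$ and cancel $n$, to get $-e\,\Omega(x)=P\,\Omega(y)$. On the residue field $P$ acts as the trace. Hence
\[-e\,\rho(\beta_E)=\Tr\bar\Omega(y).\]
Since $e$ is prime to $p$ and $\Tr\Omega(\KM_2(\ell))$ is an $\F_p$-vector space, (i) follows.
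\end{proof}

We now construct an extension $\ell/K$ for which the group $\Tr\Omega(\KM_2(\ell))$ is not generated by its singular matrices. Let $I=\{0,\dots,p-1\}^s$, a set with $g$ elements. From here on, the variables $X_1,\dots,X_{2g}$ are named $c_J$ and $c'_J$ for $J\in I$, with the $c_J$ listed first.

\begin{Proposition}\label{charp}
Let $\kappa$ be a field of characteristic $p$, let $\ell_0=\kappa(t,z_1,\dots,z_m)$ be a rational function field, and let $\ell=\ell_0(c,c')$. Let $\Gamma=\langle\sigma\rangle$ act on $\ell$ by the Witt vector translation $z\mapsto z+1$, fixing $\kappa(t,c,c')$, and put $K=\ell^\Gamma$. Then there is a homomorphism $\Phi$ from $\Tr\Omega(\KM_2(\ell))$ to an abelian group, such that:
\begin{enumerate}[\rm(i)]
\item If $\Phi(\omega)\neq0$, then $\omega$ is nonsingular.
\item $\Phi(\Tr\Omega(y))\neq0$ for some symbol $y$ with entries in $\F_p(t,z,c,c')$.
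\end{enumerate}
\end{Proposition}

\begin{proof}
By Section~\ref{witt}, $K=\kappa(t,a_1,\dots,a_m,c,c')$ and $[\ell:K]=p^m$.

\smallskip\noindent
\emph{A valuation on $\ell$.}
We choose integers $r_1,\dots,r_m\geq p+1$ in turn, and put $Z_i=t^{r_i}z_i$ and $A_i=t^{pr_i}a_i$. Take $r_i$ so large that
\[t^{pr_i}\,b_i(z_1,\dots,z_{i-1})\in t^{p+1}\F_p[t,Z_1,\dots,Z_{i-1}].\]
By \eqref{asw}, $A_i=Z_i^p-t^{(p-1)r_i}Z_i+t^{pr_i}b_i$, so
\begin{equation}\label{cong}
A_i\equiv Z_i^p\pmod{t^{p+1}\F_p[t,Z_1,\dots,Z_i]}.
\end{equation}
For $J\in I$ write $Z^J=Z_1^{J_1}\cdots Z_s^{J_s}$, and define $A^J$ in the same way. Recall that $m=s+2$, and set
\[Y=t^{-1}\Big(Z_{s+1}-\sum_{J\in I}c_JZ^J\Big),\qquad
Y'=t^{-1}\Big(Z_{s+2}-\sum_{J\in I}c'_JZ^J\Big).\]
Then $\ell=\kappa(t)(Z_1,\dots,Z_s,Y,Y',c,c')$. Give $\ell$ the Gauss valuation for \emph{these} variables, extending the $t$-adic valuation on $\kappa(t)$. Call its valuation ring $\Or_\ell$. Its residue field is
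\[\bar\ell=\kappa(Z_1,\dots,Z_s,Y,Y',c,c').\]
Note that $Z_{s+1}$ and $Z_{s+2}$ lie in $\Or_\ell$, so \eqref{cong} holds modulo $t^{p+1}\Or_\ell$ for every $i$.

\smallskip\noindent
\emph{The residue field of $K$.}
Consider the elements
\[W=t^{-p}\Big(A_{s+1}-\sum_{J\in I}c_J^pA^J\Big),\qquad
W'=t^{-p}\Big(A_{s+2}-\sum_{J\in I}(c'_J)^pA^J\Big)\]
of $K$. By \eqref{cong}, $W\equiv Y^p$ and $W'\equiv(Y')^p$ modulo $t\Or_\ell$. We have
\[K=\kappa(t)(A_1,\dots,A_s,W,W',c,c'),\]
and the listed generators are units with algebraically independent residues. So the valuation on $K$ is the Gauss valuation for these generators, and its residue field is
\[\bar K=\kappa(Z_1^p,\dots,Z_s^p,Y^p,(Y')^p,c,c').\]
Thus $[\bar\ell:\bar K]=p^{s+2}=[\ell:K]$. It follows that any lift of a $\bar K$-basis of $\bar\ell$ is a basis of $\Or_\ell$ over the valuation ring $\Or_K$.

The extension $\ell/K$ is separable, so $\Tr(\Or_\ell)$ is a nonzero finitely generated $\Or_K$-submodule of $K$, say $\Tr(\Or_\ell)=t^D\Or_K$. Then $\tau=t^{-D}\Tr$ maps $\Or_\ell$ onto $\Or_K$, and induces a nonzero $\bar K$-linear form
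\[\bar\tau:\bar\ell\longrightarrow\bar K.\]
Let $R=\bar K(Z_1,\dots,Z_s)$. This field has $\bar K$-basis $\{Z^J:J\in I\}$, and $\bar\ell=R(Y,Y')$ has degree $p^2$ over it.

\smallskip\noindent
\emph{The leading term of a trace.}
The map $\Omega$ is defined by the derivations $\partial/\partial c_J$ and $\partial/\partial c'_J$ that kill $\ell_0$. Write $\partial_J,\partial'_J,\partial_Y,\partial_{Y'}$ for the partial derivatives with respect to $c_J,c'_J,Y,Y'$ in the new variables. By the chain rule,
\[\frac{\partial}{\partial c_J}=\partial_J-t^{-1}Z^J\partial_Y,\qquad
\frac{\partial}{\partial c'_J}=\partial'_J-t^{-1}Z^J\partial_{Y'}.\]
Define vectors $\mathbf v=((Z^J)_{J\in I},0)$ and $\mathbf v'=(0,(Z^J)_{J\in I})$ in $\bar\ell^{\,2g}$. Let $f\in\ell^\times$, and let $\bar f$ be the residue of the unit obtained by dividing $f$ by a power of $t$. By \eqref{gauss}, the vector $t\lambda(f)$ is integral, with residue
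\[-\frac{\partial_Y\bar f}{\bar f}\,\mathbf v-\frac{\partial_{Y'}\bar f}{\bar f}\,\mathbf v'.\]
Hence for every $y\in\KM_2(\ell)$ the matrix $t^2\Omega(y)$ is integral, with residue $\phi(y)\,\mathbf v\wedge\mathbf v'$ for some $\phi(y)\in\bar\ell$. On a symbol,
\begin{equation}\label{jac}
\phi\{f_1,f_2\}=\frac{\partial_Y\bar f_1\,\partial_{Y'}\bar f_2-\partial_{Y'}\bar f_1\,\partial_Y\bar f_2}{\bar f_1\bar f_2}.
\end{equation}

Now let $\omega=\Tr\Omega(y)$. Then $t^{2-D}\omega=\tau(t^2\Omega(y))$ has entries in $\Or_K$, and we define $\Phi(\omega)$ to be its residue. This depends only on $\omega$, and is additive. By the above,
\begin{equation}\label{gram}
\Phi(\omega)=\begin{pmatrix}0&H\\-H&0\end{pmatrix},\qquad
H=\big(\bar\tau(\phi(y)Z^JZ^{J'})\big)_{J,J'\in I}.
\end{equation}
The matrix $H$ is the Gram matrix of the $\bar K$-bilinear form $(x,x')\mapsto\bar\tau(\phi(y)xx')$ on $R$. The radical of this form is an ideal of the field $R$. So $H$ is either zero or nonsingular. In the second case $\det(t^{2-D}\omega)$ is a unit, which proves (i).

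For (ii), take $y=\{Y-i,Y'-j\}$ with $i,j\in\F_p$. By \eqref{jac},
\[\phi(y)=\frac1{(Y-i)(Y'-j)}.\]
These $p^2$ elements form an $R$-basis of $\bar\ell$. Indeed, multiplying them by $(Y^p-Y)((Y')^p-Y')$ gives the Lagrange interpolation basis for the polynomials of degree less than $p$ in each of $Y$ and $Y'$. Since $\bar\tau\neq0$, some $i,j,J$ satisfy $\bar\tau(\phi(y)Z^J)\neq0$. For this choice of $i$ and $j$, the matrix $H$ is nonzero.
\end{proof}

It remains to realize $\ell/K$ as the residue extension of a cyclotomic extension. Let $k$ be any field with $\Q\subset k\subset\Q_p$, and put
\[d_0=p^m+m+2g+1.\]

\begin{Theorem}\label{main}
Let $d\geq d_0$, and let $F=k(\mu_q)(T_1,\dots,T_d)$ be a rational function field. There is a homomorphism $\Psi$ from ${}_n\Br(F)$ to an abelian group, such that:
\begin{enumerate}[\rm(i)]
\item If $\Psi(\beta)\neq0$, then $\per(\beta)=n$ and $n^g$ divides $\ind(\beta)$.
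\item $\Psi(\alpha_F)\neq0$ for some $\alpha\in{}_n\Br(k(\mu_q)(T_1,\dots,T_{d_0}))$.
\item $\Psi(\beta_F)=0$ for all $\beta\in{}_n\Br(k(\mu_q)(T_{d_0+1},\dots,T_d))$.
\end{enumerate}
In particular, ${}_n\Br(F)$ is not generated by its classes of index less than $n^g$.
\end{Theorem}

\begin{proof}
Let $L=k(\zeta)$, where $\zeta$ is a primitive $n$-th root of unity. The $p$-adic valuation of $k$ has a unique extension to $L$, which is discrete with residue field $\F_p$. The group $\Gamma=\Gal(L/k(\mu_q))$ is cyclic of order $p^m$, generated by $\sigma:\zeta\mapsto\zeta^u$.

Take independent variables $x_\gamma$ for $\gamma\in\Gamma$, $\eta_1,\dots,\eta_m$, $t$, $c_J$, and $c'_J$. There are $d_0$ of these. Let $S$ stand for the further variables $T_{d_0+1},\dots,T_d$, and put
\[E_0=L(x,\eta,t,S),\qquad E=E_0(c,c'),\]
with the Gauss valuations. Extend the action of $\Gamma$ to $E$ by letting it permute the $x_\gamma$ regularly and fix the other variables. It preserves the valuation, and it acts faithfully on the residue field
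\[\ell=\F_p(x,\eta,t,S,c,c').\]
Let $E^\flat=L(x,\eta,t,c,c')$. By Speiser's lemma, $L(x)^\Gamma$ is rational over $k(\mu_q)$ in $p^m$ variables. So we may identify the fixed field $F^\flat$ of $E^\flat$ with $k(\mu_q)(T_1,\dots,T_{d_0})$, and $E^\Gamma=F^\flat(S)$ with $F$. The hypotheses of Proposition~\ref{norm} hold.

We claim that $\ell$ has the form required in Proposition~\ref{charp}. By Section~\ref{witt} there is a vector $\xi\in\Witt_m(\F_p(x))$ with $\sigma\xi=\xi+1$. Let $z=\xi+\eta$, the sum of Witt vectors. Then $\sigma z=z+1$. Since $z_i-\eta_i$ is a polynomial in $\eta_1,\dots,\eta_{i-1}$ over $\F_p(x)$, we have $\F_p(x,\eta)=\F_p(x,z)$, and the $x_\gamma$ and $z_i$ are algebraically independent. The group $\Gamma$ acts faithfully on $\F_p(z)$ and permutes the $x_\gamma$. Speiser's lemma now gives $p^m$ invariant variables $x'$ with $\F_p(z)(x)=\F_p(z)(x')$. Therefore the residue field of $E_0$ is
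\[\ell_0=\kappa(t,z_1,\dots,z_m),\qquad\text{where }\kappa=\F_p(x',S)\text{ is fixed by }\Gamma.\]
This proves the claim.

By Proposition~\ref{norm}(i) we may define
\[\Psi(\beta)=\Phi(\rho(\beta_E)),\qquad\beta\in{}_n\Br(F),\]
with $\Phi$ as in Proposition~\ref{charp}. If $\Psi(\beta)\neq0$, then $\rho(\beta_E)$ is nonsingular. By Proposition~\ref{index}, $\per(\beta_E)=n$ and $n^g$ divides $\ind(\beta_E)$. The period and index of $\beta_E$ divide those of $\beta$, so (i) holds.

The symbol $y$ of Proposition~\ref{charp}(ii) has entries in $\F_p(x,\eta,t,c,c')$, which is the residue field of $E^\flat$. Lift the entries to units, to get $\tilde y\in\KM_2(E^\flat)$, and put
\[\alpha=\cor_{E^\flat/F^\flat}\,h(\tilde y).\]
Then $\alpha_E=\sum_\gamma\gamma h(\tilde y)_E$, so $\rho(\alpha_E)=\Tr\Omega(y)$ by Proposition~\ref{norm}(ii). Hence $\Psi(\alpha_F)\neq0$, which is (ii).

Finally, if $\beta\in{}_n\Br(k(\mu_q)(S))$, then $\beta_E=h(w)$ for some $w$ coming from $\KM_2(E_0)$. Since $\lambda$ vanishes on $E_0^\times$, we have $\Omega(w)=0$. This proves (iii).
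\end{proof}

\begin{Remark}
The homomorphism $\Psi$ also vanishes on the image of ${}_n\Br(F_1)$, for every intermediate field $k\subset F_1\subset F$ of transcendence degree less than $2g$ over $k$. For if $\beta\in{}_n\Br(F_1)$, then $\beta_E=h(w)$ with $w$ coming from $\KM_2(F_1(\zeta))$. The vectors $\lambda(a)$ with $a\in F_1(\zeta)^\times$ lie in the $E$-span of those attached to a transcendence basis, so $\Omega(w)$ is singular. Thus ${}_n\Br(F)$ is not generated by $n$-torsion classes that depend on fewer than $2g$ parameters.
\end{Remark}

A second corestriction removes the $q$-th roots of unity from the ground field.

\begin{Theorem}\label{overk}
Let $k$ be a field with $\Q\subset k\subset\Q_p$, and let $F_0$ be a rational function field over $k$ in $d\geq[k(\mu_q):k]\,d_0$ variables. Then there is a class $\alpha_0\in\Br(F_0)$ of period $n$ such that every expression
\[\alpha_0=\beta_1+\dots+\beta_r,\qquad\beta_i\in{}_n\Br(F_0),\]
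has a term of period $n$ whose index is divisible by $n^g$.
\end{Theorem}

\begin{proof}
Let $\Delta=\Gal(k(\mu_q)/k)$, and let $F=k(\mu_q)(T_1,\dots,T_d)$. Choose $|\Delta|$ disjoint blocks of $d_0$ variables each, the first being $T_1,\dots,T_{d_0}$, and number the variables within each block. Extend the action of $\Delta$ to $F$ by letting it permute the blocks regularly, respecting the numbering, and fix any remaining variables. By Speiser's lemma we may identify $F^\Delta$ with $F_0$.

Take $\Psi$ and $\alpha$ from Theorem~\ref{main}, and put $\alpha_0=\cor_{F/F_0}(\alpha_F)$. This class is killed by $n$. For $\delta\neq1$ in $\Delta$, the class $\delta\alpha_F$ comes from an $n$-torsion class over $k(\mu_q)(T_{d_0+1},\dots,T_d)$. By parts (ii) and (iii) of Theorem~\ref{main},
\[\Psi((\alpha_0)_F)=\sum_{\delta\in\Delta}\Psi(\delta\alpha_F)=\Psi(\alpha_F)\neq0.\]
So $\per(\alpha_0)=n$ by part (i). In any expression as in the statement, some $i$ has $\Psi((\beta_i)_F)\neq0$, and part (i) applies to this term.
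\end{proof}

\begin{Corollary}
\begin{enumerate}[\rm(i)]
\item Let $N$ be a positive integer divisible by $32$ or by the fourth power of an odd prime. For all large $d$, the group ${}_N\Br(\Q(T_1,\dots,T_d))$ is not generated by central simple algebras of degree $N$.
\item For a power $n$ of $p$, let $\varepsilon(n)$ be the least integer such that ${}_n\Br(F)$ is generated in index at most $n^{\varepsilon(n)}$ for every field $F$ of characteristic zero, assumed to contain $\sqrt{-1}$ if $p=2$. Then
\begin{align*}
n/p^3\leq\varepsilon(n)\leq n/p&\qquad\text{if $p$ is odd and $n\geq p^4$,}\\
n/16\leq\varepsilon(n)\leq n/2&\qquad\text{if $p=2$ and $n\geq32$.}
\end{align*}
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i), choose $p$ so that $qp^3$ divides $N$, and let $n$ be the $p$-part of $N$. Suppose the class $\alpha_0$ of Theorem~\ref{overk} is a sum of classes of index dividing $N$. Taking $p$-primary components, it is a sum of classes of index dividing $n$. This is impossible, since $g\geq2$. In (ii), the lower bounds come from Theorem~\ref{main}, and the upper bounds are Merkurjev's \cite{M85}.
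\end{proof}

\begin{Example}
The smallest case is $p=2$ and $s=1$, where $n=32$, $g=2$, and $d_0=16$. Here $R=\bar K(Z_1)$ is an inseparable quadratic extension of $\bar K$, and the matrix in \eqref{gram} is
\[H=\begin{pmatrix}a&b\\b&aZ_1^2\end{pmatrix},\qquad a=\bar\tau(\phi(y)),\quad b=\bar\tau(\phi(y)Z_1).\]
Its determinant $a^2Z_1^2-b^2$ vanishes only when $a=b=0$, because $Z_1^2$ is not a square in $\bar K$. So over $\Q(\sqrt{-1})(T_1,\dots,T_{16})$, and over $\Q(T_1,\dots,T_{32})$, every generating set for the $32$-torsion of the Brauer group contains a class of index at least $1024$.
\end{Example}

\begin{thebibliography}{99}

\bibitem{Alb}
A.~A. Albert.
Simple algebras of degree $p^e$ over a centrum of characteristic $p$.
\emph{Trans. Amer. Math. Soc.}, 40:112--126, 1936.

\bibitem{AFSS}
J.~K. Arason, B.~Fein, M.~Schacher, and J.~Sonn.
Cyclic extensions of $K(\sqrt{-1})/K$.
\emph{Trans. Amer. Math. Soc.}, 313:843--851, 1989.

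\bibitem{ABGV}
A.~Auel, E.~Brussel, S.~Garibaldi, and U.~Vishne.
Open problems on central simple algebras.
\emph{Transform. Groups}, 16:219--264, 2011. arXiv:1006.3304.

\bibitem{BV}
P.~Belmans and M.~Van den Bergh.
Division algebras of degree $5$ are cyclic.
arXiv:2612.05994, 2026.

\bibitem{BK}
S.~Bloch and K.~Kato.
$p$-adic \'etale cohomology.
\emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 63:107--152, 1986.

\bibitem{Br}
E.~Brussel.
Noncyclic division algebras over fields of Brauer dimension one.
arXiv preprint, March 2019.

\bibitem{BMT}
E.~Brussel, K.~McKinnie, and E.~Tengan.
Cyclic length in the tame Brauer group of the function field of a $p$-adic curve.
\emph{Amer. J. Math.}, 138:251--286, 2016.

\bibitem{GS}
P.~Gille and T.~Szamuely.
\emph{Central Simple Algebras and Galois Cohomology}.
Cambridge University Press, 2006.

\bibitem{Ka}
B.~Kahn.
Comparison of some field invariants.
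\emph{J. Algebra}, 232:485--492, 2000.

\bibitem{Mat}
E.~Matzri.
All dihedral division algebras of degree five are cyclic.
\emph{Proc. Amer. Math. Soc.}, 136:1925--1931, 2008.

\bibitem{M83}
A.~S. Merkurjev.
Brauer groups of fields.
\emph{Comm. Algebra}, 11:2611--2624, 1983.

\bibitem{M85}
A.~S. Merkurjev.
On the structure of the Brauer group of fields.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 49:828--846, 1985.

\bibitem{MS}
A.~S. Merkurjev and A.~A. Suslin.
$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism.
\emph{Math. USSR-Izv.}, 21:307--340, 1983.

\bibitem{MW}
J.~Min\'a\v{c} and A.~Wadsworth.
The first two cohomology groups of some Galois groups.
arXiv:math/0304202, 2003.

\bibitem{PS}
R.~Parimala and V.~Suresh.
Period-index and $u$-invariant questions for function fields over complete discretely valued fields.
\emph{Invent. Math.}, 197:215--235, 2014.

\bibitem{Se}
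J.-P. Serre.
\emph{Local Fields}.
Springer, 1979.

\bibitem{Vi}
U.~Vishne.
Galois cohomology of fields without roots of unity.
\emph{J. Algebra}, 279:451--492, 2004.

\end{thebibliography}

\end{document}
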